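\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts}

\newcommand {\C} {{\mathbb C}}
\newcommand {\R} {{\mathbb R}}
\newcommand {\Q} {{\mathbb Q}}
\newcommand {\PP} {{\mathbb P}}
\newcommand {\cR} {{\mathcal R}}
\newcommand {\cB} {{\mathcal B}}
\newcommand {\fs} {{\mathfrak s}}
\newcommand {\ov} {\overline}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}

\begin{document}

\title{Strong rigidity holds for seminegatively curved K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

This paper shows that the strong rigidity theorem for K\"ahler manifolds
needs no strict negativity. Suppose that $Y$ is a compact K\"ahler manifold
of dimension at least two, that its curvature is strongly seminegative in
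the sense of Siu, and that its universal cover is not a Riemannian product.
We prove that every compact K\"ahler manifold homotopy equivalent to $Y$ is
biholomorphic to $Y$ or to its conjugate. For surfaces, the hypothesis on the
curvature just says that the sectional curvature is nonpositive, so
this settles the rigidity problem for nonpositively curved K\"ahler surfaces.
The problem goes back to Yau, who conjectured rigidity for negative
sectional curvature (see \cite{cy}). Siu \cite{siu1} proved it for
strongly negative curvature. He also treated seminegative curvature when the
null directions satisfy a nondegeneracy condition, and this covers the
irreducible symmetric domains \cite{siu2}. Irreducible quotients of
polydiscs were handled by Jost and Yau \cite{jy} and Mok \cite{mok}.
The closest precedent is the work of Zheng \cite{zheng}. He showed that a
nonpositively curved K\"ahler surface of general type satisfies
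$c_1^2\ge 2c_2$, and that it is strongly rigid if the inequality is strict.
To our knowledge, the case of equality was understood only for real analytic
metrics. We will see that equality always forces the universal cover to be a
product (corollary~\ref{cor:surf}). The step from analytic to smooth metrics
is not a formality. A nonpositively curved graph manifold is a product near
each of its points, and yet its universal cover can be irreducible.

The main result is theorem~\ref{thm:main}, and its proof has two halves.
In the first, we show that nothing like a graph manifold exists in K\"ahler
geometry: if the curvature tensor looks at every point like that of a product of
curves, then the universal cover is a product of curves
(theorem~\ref{thm:diag}). In the second, we show that a harmonic homotopy
equivalence which is neither holomorphic nor antiholomorphic forces the
curvature to have this form. Both halves use theorems of Liu \cite{liu} on
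Euclidean factors. In dimension three or more, we need Siu's curvature condition
in order to know that harmonic maps are pluriharmonic, and we make no claim
there about metrics which only have nonpositive sectional curvature.

The last section gives an application to algebraic geometry. Every closed
oriented manifold receives a map of nonzero degree from a negatively
curved one \cite{ontaneda}. The holomorphic analogue turns out to be false. For
instance, no branched cover of a very general quintic surface has a K\"ahler
metric of nonpositive sectional curvature.

\section{Preliminaries}

Manifolds are connected, metrics are $C^\infty$, and dimensions are complex.
Let $(Y,g)$ be a K\"ahler manifold of dimension $n$, and let $T=T^{1,0}Y$.
We extend $g$, the connection $\nabla$ and the curvature
$R(u,v)=[\nabla_u,\nabla_v]-\nabla_{[u,v]}$ to $T\oplus\ov T$ by complex
linearity, and we write $\langle a,b\rangle=g(a,\bar b)$. A subspace of $T$ is
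identified with a space of real tangent vectors by $a\mapsto a+\bar a$.
For $a,b,c,d\in T$ and a unitary basis $e_i$, set
$$H(a,b;c,d)=-g(R(a,\bar c)b,\bar d),\qquad
\rho(a,c)=\sum_i H(a,e_i;c,e_i).$$
Thus $H$ is a Hermitian form on $S^2T$, and $\rho$ is minus the Ricci tensor.
The second Bianchi identity says that $(\nabla_zH)(a,b;c,d)$ is symmetric in
$z,a,b$, and that $(\nabla_{\bar z}H)(a,b;c,d)$ is symmetric in $z,c,d$.
We call $Y$ {\em locally irreducible} if its restricted holonomy group acts
irreducibly. For compact $Y$, this means that the universal cover is not
a Riemannian product.

The curvature is {\em strongly seminegative} if
$g(R(u,v)\bar v,\bar u)\le 0$ for all $u,v\in T\oplus \ov T$. Since
\begin{equation}\label{eq:siu}
-g(R(u,v)\bar v,\bar u)=H(a,b;a,b)+H(c,d;c,d)-2\re H(a,d;b,c)
\end{equation}
for $u=a+\bar d$ and $v=c+\bar b$, this agrees with the definition in
\cite{siu1}. It implies that the sectional and bisectional curvatures are
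nonpositive. By rescaling $a$ in (\ref{eq:siu}), we see that it also gives
\begin{equation}\label{eq:null}
H(a,b;a,b)=0\ \Longrightarrow\ R(a,\bar b)=0.
\end{equation}
The following is known \cite{zheng}.

\begin{lemma}\label{lemma:surf}
A K\"ahler surface of nonpositive sectional curvature has nonpositive
curvature operator. In particular, its curvature is strongly seminegative.
\end{lemma}

\begin{proof}
The curvature operator only sees the $(1,1)$ part of a bivector. Up to sign,
a real bivector of type $(1,1)$ can be written as
$i(a\wedge\bar a\pm b\wedge\bar b)$. With the plus sign, the value of the
curvature form on it is a sum of bisectional curvatures. With the minus sign,
the bivector is half of the $(1,1)$ part of $(x+\bar x)\wedge(y+\bar y)$, where
$x=a+b$ and $y=-i(a-b)$. So the value is a nonnegative multiple of a
sectional curvature.
\end{proof}

We say that a decomposition $T=\bigoplus V_i$, not necessarily orthogonal,
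{\em splits} $H$ if $R(V_i,\ov V_j)=0$ for $i\not=j$. Equivalently,
$H(a,b;c,d)$ vanishes on vectors taken from the summands unless all four come
from the same one. A summand $V$ is {\em nondegenerate} if
$H(a,\cdot\,;\cdot,\cdot)\not=0$ for every nonzero $a\in V$. This is automatic
where $\rho>0$. Arguments of the next kind are familiar from Szab\'o's work
\cite{szabo}.

\begin{lemma}\label{lemma:bianchi}
Let $T=V\oplus V'$ be a decomposition into smooth subbundles, over an open set,
which splits $H$.
\begin{enumerate}
\item If $V$ is nondegenerate, then $V'$ is tangent to a totally geodesic
foliation.
\item If $\rho>0$, then $V$ and $V'$ are orthogonal and parallel.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Leibniz rule, every covariant derivative of $H$ vanishes when two of the four
arguments lie in $V$ and two lie in $V'$. Similarly, if $y$ is a section of $V'$
and $a,c,d\in V$, then
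\begin{equation}\label{eq:leibniz}
(\nabla_\xi H)(y,a;c,d)=-H((\nabla_\xi y)_V,a;c,d)
\end{equation}
for any $\xi$, where the subscript denotes the component in $V$. For $z\in V'$,
we have
$$(\nabla_zH)(y,a;c,d)=(\nabla_aH)(y,z;c,d)=0,$$
$$(\nabla_{\bar z}H)(y,a;c,d)=(\nabla_{\bar c}H)(y,a;z,d)=0.$$
Hence $\nabla_zy$ and $\nabla_{\bar z}y$ lie in $V'$, which is (1).

In case (2), both $V$ and $V'$ are totally geodesic. So the vectors
$R(a,\bar c)b$, with $a,b,c\in V$, lie in $V$. The orthogonal complement of their
span is $V'$, by nondegeneracy. Therefore $V'^\perp\subseteq V$, and equality
holds by counting dimensions. Two complementary, orthogonal, totally geodesic
distributions are parallel.
\end{proof}

We will use the following three statements from \cite{liu}. The first was
conjectured by Yau, and proved for analytic metrics by Wu and Zheng \cite{wz}.

\begin{thm}[Liu]\label{thm:liu}
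Let $Y$ be a compact K\"ahler manifold of nonpositive bisectional curvature,
with universal cover $M$.
\begin{enumerate}
\item A finite cover of $Y$ is a holomorphic bundle of flat tori, locally an
isometric product over the base, over a compact K\"ahler manifold $N$. Moreover,
$c_1(N)<0$ and the Ricci tensor of $N$ is negative definite somewhere.
\item If $M$ has no Euclidean factor, then $\rho>0$ at some point.
\item If $Y$ contains a complete, flat, totally geodesic, immersed complex
submanifold of positive dimension, on whose tangent bundle $\rho$ vanishes, then
$M$ has a Euclidean factor.
\end{enumerate}
\end{thm}

Finally, we recall some facts about a complete simply connected manifold $M$ of
nonpositive sectional curvature \cite[\S\S1--2]{bgs}. A complete totally geodesic
immersed submanifold $Z$ is embedded and convex. Every point of $M-Z$ lies on a
unique geodesic perpendicular to $Z$, and this geodesic realizes the distance to
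$Z$. The function $d(\cdot,Z)$ is convex. Two such submanifolds are called
{\em parallel} if their Hausdorff distance is finite. This holds if they have the same
dimension and the distance to one is constant on the other. The union of all
submanifolds parallel to $Z$ is a closed convex set. It is isometric to a
product $Z\times D$, whose slices $Z\times\{b\}$ are these submanifolds.

\section{Diagonal curvature}

We say that $H$ is {\em diagonal} at a point if it is split by an orthogonal
decomposition of $T$ into lines.

\begin{thm}\label{thm:diag}
Let $Y$ be a compact K\"ahler manifold of nonpositive sectional curvature.
If $H$ is diagonal at every point, then the universal cover of $Y$ is a product of
one dimensional K\"ahler manifolds.
\end{thm}

For use in the next section, we begin with a slightly larger class of tensors.
A nonzero subspace $V\subseteq T$ at a point is a {\em block} if
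$V\oplus V^\perp$ splits $H$, and if $V$ has a unitary basis $e_1,\ldots,e_m$ with
\begin{equation}\label{eq:round}
H(e_i,e_j;e_k,e_l)=\kappa\,(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}
+\delta_{ij}\delta_{kl})
\end{equation}
for some $\kappa>0$. Then $H$ is positive definite on $S^2V$, and $\rho$ is
$(m+2)\kappa$ times the metric on $V$. Call $H$ {\em elementary} if $T$ is
the orthogonal sum of some blocks and of a subspace on which $H$ vanishes.
When the curvature is nonpositive, $H$ is diagonal exactly when it is elementary
with one dimensional blocks. Both conditions are closed, because the unitary
group is compact.

\begin{lemma}\label{lemma:smooth}
Suppose that $H$ is elementary everywhere. Then distinct blocks at a point are
orthogonal, and each of them lies in one summand of any orthogonal decomposition
which splits $H$. Every block extends uniquely to a germ of a smooth field of
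blocks.
\end{lemma}

\begin{proof}
Let $T'$ be an orthogonal sum of blocks $V_i$. Consider the endomorphisms $S$ of
$T'$ which satisfy
\begin{equation}\label{eq:centroid}
H(Sa,b;c,d)=H(a,Sb;c,d)\quad\mbox{for all }a,b,c,d\in T'.
\end{equation}
Taking $a\in V_i$ and $b,c,d\in V_j$, with $j\not=i$, shows that $S$ preserves each
$V_i$. Then $Sa\cdot b=a\cdot Sb$ in $S^2V_i$ by definiteness, so $S$ is a scalar
on $V_i$. Thus the solutions form the algebra spanned by the projections to the
$V_i$. We can take $T'=(\ker\rho)^\perp$. The projections of an orthogonal
splitting of $H$ preserve this space and satisfy (\ref{eq:centroid}). A block
has no further splitting, since $H$ is definite on it. The first two assertions
follow.

Now fix a point $p$, and choose $\delta>0$ below the positive eigenvalues of
$\rho_p$. Near $p$, let $T'$ be the sum of the eigenspaces of $\rho$ with
eigenvalue greater than $\delta$. This is a smooth bundle whose fibers are sums of
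blocks. If $p_k\to p$, then a subsequence of the decompositions of $T'_{p_k}$ into
blocks converges to the decomposition of $T'_p$. So the number of blocks in $T'$
is constant near $p$, and the solutions of (\ref{eq:centroid}) form a smooth
bundle. The blocks are the eigenspaces of a general section of it.
\end{proof}

The next proof adapts the Riccati equation used in the study of nullity
foliations \cite{ferus, wz}.

\begin{lemma}\label{lemma:parallel}
Suppose that $Y$ is complete and that $H$ is elementary everywhere. Then every
smooth local field of blocks $V$ is parallel. Along a geodesic which starts in a
direction orthogonal to $V$, the parallel translate of $V$ remains a block for all
time, with constant $\kappa$.
\end{lemma}

\begin{proof}
By lemma~\ref{lemma:bianchi}, $V^\perp$ is totally geodesic. Let $y$ be a
section of $V^\perp$, and let $\tau$ be the antilinear map of $V$ fixing the basis
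in (\ref{eq:round}). For $a,b,c,d\in V$, equation (\ref{eq:leibniz}) and the
Bianchi identity give
$$(\nabla_yH)(a,b;c,d)=-H((\nabla_ay)_V,b;c,d).$$
This is symmetric in $a,b$. So $(\nabla_ay)_V=sa$ for a scalar $s$, as in
(\ref{eq:centroid}). In the same way, $H((\nabla_{\bar a}y)_V,b;c,d)$ is symmetric
in $a,c$. Write $(\nabla_{\bar a}y)_V=S\tau a$. As (\ref{eq:round}) is symmetric in
all four indices, $S$ satisfies (\ref{eq:centroid}), so it is a scalar $s'$.
Both $s$ and $s'$ depend linearly on the value of $y$. For the real vector
$\xi=y+\bar y$, let $C$ be the real endomorphism $v\mapsto(\nabla_v\xi)_V$ of
$V$. We have found that
$$Ca=sa+s'\tau a,\qquad \xi(\log\kappa)=-2\re s=-\frac1m\tr_\R C .$$

Let $\gamma$ be the geodesic with $\gamma'(0)=\xi$. For as long as the field of
blocks can be continued along $\gamma$, the geodesic stays tangent to $V^\perp$,
and $V$ is parallel along it. Since $R(V,\gamma')=0$, the endomorphism $C(t)$
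attached to $\gamma'(t)$ satisfies $C'=-C^2$ in a parallel frame. Hence
$$C(t)=C(0)(1+tC(0))^{-1},\qquad
\kappa(t)=\kappa(0)\,{\det}_\R(1+tC(0))^{-1/m}.$$
In particular, $\kappa$ cannot tend to $0$ in finite time. So the limit of $V$ at
any finite time is again a block, and by lemma~\ref{lemma:smooth} the continuation
exists for all $t\in\R$. It follows that $C(0)$ has no nonzero real eigenvalue.
After multiplying $y$ by a complex number of modulus one, we can assume that $s$
is real. The eigenvalues of $C(0)$ are then $s\pm|s'|$. Therefore $s=s'=0$,
which proves both assertions.
\end{proof}

In the next two lemmas, $Y$ is as in theorem~\ref{thm:diag}, $n\ge 2$, and
the universal cover $M$ has no Euclidean factor. Let $\Gamma=\pi_1(Y)$. The
blocks are now lines. By lemma~\ref{lemma:smooth}, the pairs $(p,L)$, with $L$ a
block at $p\in M$, form a manifold which is locally isomorphic to $M$. It is
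foliated by $L^\perp$, and the leaves are totally geodesic and complete by
lemma~\ref{lemma:parallel}. So $\exp_p(L^\perp)$ is a complete totally geodesic
complex hypersurface of $M$. We call it a {\em wall}. The normal line of a wall
is a block at each of its points, with the same $\kappa$.

Fix a wall $Z=\exp_p(L^\perp)$, and let $P=Z\times D$ be the union of the
submanifolds parallel to it. This set has nonempty interior. To see this, move $p$
along a short path tangent to $L$, and carry a vector of $L^\perp$ along by parallel
translation. The resulting geodesics lie in walls. Their variation fields start
in $L$ with zero derivative, so they are parallel. Thus the walls through the
points of the path are parallel to $Z$.

It follows that $P$ is the closure of its interior, which is a K\"ahler product.
Each slice $Z_b=Z\times\{b\}$, including those on the boundary, is therefore a
complex hypersurface, and its tangent and normal spaces split $H$.
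By lemma~\ref{lemma:smooth},
\begin{equation}\label{eq:meet}
\mbox{a wall which meets $Z_b$ either equals $Z_b$ or is orthogonal to it.}
\end{equation}
Also, the restriction of $\rho$ to $TZ_b$ is minus the Ricci tensor of
$Z_b\cong Z$.

\begin{lemma}\label{lemma:dense}
There are constants $r,c>0$ such that each ball of radius $r$ in $Z$ contains a
point where $\rho\ge c$ on $TZ$.
\end{lemma}

\begin{proof}
Otherwise, for each $k$ there is a ball of radius $k$ containing no point where
$\rho\ge 1/k$ on $TZ$. Move the centers into a compact set by elements of $\Gamma$,
and pass to a subsequence. As $\kappa$ is constant on the normal lines of $Z$, the
translates of $Z$ converge to a wall $Z_\infty$, and $\rho$ is degenerate at every
point of $Z_\infty$. Choose a point of $Z_\infty$ where the number $j$ of blocks is as
large as possible. Then $j<n$. The $j$ walls through this point, one of which is
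$Z_\infty$, intersect in a complete totally geodesic complex submanifold $F$ of
dimension $n-j$. Their normals give $j$ blocks at each point of $F$, and there can
be no others. So $F$ is flat and $\rho$ vanishes on $TF$. This contradicts
theorem~\ref{thm:liu}(3).
\end{proof}

\begin{lemma}\label{lemma:near}
There is an $\epsilon>0$ with the following property. If a wall $Z'$ is disjoint
from a slice $Z_b$, and passes within distance $\epsilon$ of it, then $Z'$ is
parallel to $Z$.
\end{lemma}

\begin{proof}
Call $w\in Z_b$ good if $\rho\ge c$ on $T_wZ_b$. Every ball of radius $r$ in $Z_b$
contains a good point. At such a point, $T_wZ_b$ is a sum of $n-1$ blocks. These
extend to parallel fields of blocks on a ball around $w$ in $M$; let $\Lambda$ be
their sum. The radius of the ball can be chosen independently of $w$ and $b$,
since the set of all blocks on which $\rho\ge c$ is compact modulo $\Gamma$.

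Let $d$ be the restriction of $d(\cdot,Z_b)$ to $Z'$. It is smooth and convex. Let
$K\subseteq Z'$ be the set where it attains its minimum. We claim that there is an
$\eta\in(0,1)$, independent of $Z'$ and $b$, such that:
\begin{enumerate}
\item[$(*)$] If $x\in Z'$, if $w$ is good, and if $(x,T_xZ')$ is within $\eta$ of
$(w,T_wZ_b)$ in the Grassmann bundle, then $x\in K$.
\end{enumerate}
Indeed, for small $\eta$, the normal line of $Z'$ at $x$ is a block which is
different from those in $\Lambda$. So $T_xZ'=\Lambda_x$. The shortest geodesic from
$x$ to $Z_b$ is orthogonal to $\Lambda$ at its foot, hence also at $x$. Thus $x$
is a critical point of $d$, and so it lies in $K$.

Next, we can choose $\epsilon$ so that whenever $p\in Z'$ and $d(p)\le\epsilon$, the
hypersurfaces $Z'$ and $Z_b$, together with their tangent spaces, are within $\eta$
of each other on the ball of radius $2r+5$ around $p$. If not, we could use
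$\Gamma$ to extract a limit consisting of two distinct complete totally geodesic
complex hypersurfaces through a common point. Two distinct complex hyperplanes
are transverse. So the hypersurfaces in the approximating pairs would eventually
intersect, which is contrary to assumption.

With this choice, $(*)$ shows that the closed convex set $K$ is nonempty, and
clearly $d\le \epsilon$ on $K$. Suppose that $K\not=Z'$. Then there are points
$x\in Z'$ and $p\in K$ with $d(x,K)=d(x,p)=r+2$. Apply the previous paragraph at $p$.
We find a point of $Z_b$ within $\eta$ of $x$, then a good point $w$ within $r$ of
it, and then by $(*)$ a point of $K$ within $\eta$ of $w$. This gives
$d(x,K)\le r+2\eta$, which is false. So $d$ is constant, and $Z'$ is
parallel to $Z_b$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:diag}]
By theorem~\ref{thm:liu}(1), the universal cover is the product of a Euclidean
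space and the universal cover of $N$. So we can replace $Y$ by $N$, and assume that
$M$ has no Euclidean factor and that $\rho>0$ at some point. We can also
assume that $n\ge 2$. It is enough to show that $P=M$ for every wall $Z$. For then
the $n$ blocks at a point where $\rho>0$ extend to parallel line fields on $M$,
and de Rham's theorem applies.

Since $P$ is closed, we need only show that it contains the
$\epsilon$-neighborhood of each slice $Z_b$. Let $\gamma(s)$, $0\le s<\epsilon$, be
a unit speed geodesic leaving $Z_b$ orthogonally. We claim that every block $L$
at $\gamma(s)$ is either equal or orthogonal to the complex line $\C\gamma'(s)$.
Let $Z'$ be the wall of $L$. If $Z'$ is parallel to $Z$, then $\gamma([0,s])$ lies
in a fiber $\{w\}\times D$ of $P$, and $L=\C\gamma'(s)$. Otherwise, by
lemma~\ref{lemma:near} and (\ref{eq:meet}), $Z'$ meets $Z_b$ orthogonally. Then
$Z'$ is the union of the geodesics perpendicular to $Z_b$ at the points of
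$Z'\cap Z_b$. By uniqueness of perpendiculars, $\gamma$ is one of these. Thus
$\gamma'(s)$ is orthogonal to $L$, and the claim is proved.

Consequently $R(\gamma',v)=0$ whenever $v$ is orthogonal to $\C\gamma'$. The normal
bundle of $Z_b$ is flat, so $\gamma'(0)$ extends to a parallel normal field $\nu$
on $Z_b$. For a geodesic $w(t)$ of $Z_b$, consider the map
$(s,t)\mapsto\exp_{w(t)}(s\nu)$. By what we have just shown, the Jacobi field
$\partial_t$ is parallel in the $s$ direction, and $R(\partial_s,\partial_t)=0$.
Hence $\nabla_s\nabla_t\partial_t=0$, and the $t$-curves are geodesics.
So $w\mapsto\exp_w(s\nu)$ is an isometric and totally geodesic immersion of $Z_b$.
Its image is parallel to $Z$ and contains $\gamma(s)$.
\end{proof}

The inequality in the next statement is Zheng's.

\begin{cor}\label{cor:surf}
A compact K\"ahler surface of nonpositive sectional curvature satisfies
$c_1^2\ge 2c_2$. Equality holds if and only if the universal cover is a product of
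two one dimensional K\"ahler manifolds.
\end{cor}

\begin{proof}
Let $\cR_\pm$ be the diagonal blocks of the curvature operator $\cR$ with respect
to $\Lambda^2=\Lambda^+\oplus\Lambda^-$. They have the same trace. So by the
signature formula, $c_1^2-2c_2$ is a positive multiple of
$\int(|\cR_+|^2-|\cR_-|^2)$. The K\"ahler condition implies that $\cR_+$ has rank at
most one, and $\cR_-$ is semidefinite by lemma~\ref{lemma:surf}. Hence the
integrand is nonnegative, and it vanishes exactly where $\cR_-$ has rank at most one.
As $\cR$ is semidefinite, this happens exactly when $\cR$ kills a real
plane in $\Lambda^-$. We can identify $\Lambda^-$ with the traceless Hermitian
matrices. Any plane in this space consists of the off-diagonal matrices for a
suitable unitary basis $e_1,e_2$. So the condition is that $R(e_1,\bar e_2)=0$ for
some such basis, which says that $H$ is diagonal. Now apply the theorem.
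\end{proof}

\section{Main theorem}

\begin{thm}\label{thm:main}
Let $Y$ be a locally irreducible compact K\"ahler manifold of dimension $n\ge 2$
with strongly seminegative curvature. Then every homotopy equivalence from a compact
K\"ahler manifold $X$ to $Y$ is homotopic to a biholomorphic or a conjugate
biholomorphic map.
\end{thm}

Combining this with lemma~\ref{lemma:surf} gives:

\begin{cor}
Let $Y$ be a compact K\"ahler surface of nonpositive sectional curvature. Either its
universal cover is a product of two one dimensional K\"ahler manifolds, or every
compact K\"ahler manifold homotopy equivalent to $Y$ is biholomorphic to $Y$ or to
its conjugate.
\end{cor}

The argument occupies the rest of this section, and it runs as follows.

\begin{enumerate}
\item[A)] We replace the homotopy equivalence by a pluriharmonic map $f$. The
restriction of $df$ to $T^{1,0}X$ has two components $f'$ and $f''$, and we have to
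show that one of them vanishes.

\item[B)] If $f''$ has a kernel everywhere, then this kernel gives a parallel
subbundle of $f^*T$ (lemma~\ref{lemma:kernel}). Irreducibility then forces
$f''=0$ (lemma~\ref{lemma:descend}). The same applies to $f'$.

\item[C)] Otherwise, $f'$ and $f''$ are generically invertible. Their ratio imposes
an extra symmetry on $H$. In lemmas~\ref{lemma:algebra} to \ref{lemma:isdiag}, we
deduce that $H$ is diagonal.

\item[D)] Theorem~\ref{thm:diag} shows that this last case cannot occur.
\end{enumerate}

Note that $\dim X=n$. By \cite{es}, the given map is homotopic to a harmonic map
$f:X\to Y$. It has degree $\pm1$, so it is surjective. Let $W=df(T^{1,0}X)$, and write
$$df|_{T^{1,0}X}=f'+f'',\qquad f':T^{1,0}X\to f^*T,\quad
f'':T^{1,0}X\to f^*\ov T.$$
The theorem of Siu and Sampson \cite{siu1, sampson} applies to harmonic maps from a
compact K\"ahler manifold to a strongly seminegative one. It says that $f'$ and $f''$
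are annihilated by $\nabla^{0,1}$, and that
\begin{equation}\label{eq:ss}
g(R(u,v)\bar v,\bar u)=0\quad\mbox{for }u,v\in W.
\end{equation}
The first statement means that $\nabla^{0,1}(df(z))=0$ for holomorphic vector fields
$z$. Differentiating again and conjugating, we get $R(u,v)\ov W=0$ for $u,v\in W$.
Since $R(u,v)$ preserves $T$ and $\ov T$,
\begin{equation}\label{eq:kills}
R(u,v)\ov{f''z}=0\quad\mbox{for }u,v\in W,\ z\in T^{1,0}X.
\end{equation}
It also follows that
$$\phi(z_1,z_2)=g(f'z_1,f''z_2)$$
is a holomorphic tensor on $X$.

If a section of a bundle with connection on $X$ is annihilated by $\nabla^{0,1}$
and vanishes on a nonempty open set, then it vanishes everywhere. This can be seen
by restricting to holomorphic discs, on which $\nabla^{0,1}$ defines a holomorphic
structure. By applying this to exterior powers, we see that $f'$, $f''$ and $f'+f''$
all attain their maximal ranks on a dense open set $X'$. By
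theorem~\ref{thm:liu}(2) and Sard's theorem, there is a nonempty open set
$O\subseteq X'$ which $f$ maps diffeomorphically onto an open set where $\rho>0$.
In particular, $f'+f''$ is injective on $X'$.

\begin{lemma}\label{lemma:kernel}
The bundle $E=f'(\ker f'')$ on $X'$ extends to a parallel subbundle of $f^*T$ on $X$.
\end{lemma}

\begin{proof}
Let $k$ be the rank of $f''$ on $X'$, and let $E'\subseteq f^*T$ be the conjugate of
its image. The ranks of $E$ and $E'$ are $n-k$ and $k$. We have $E\subseteq W$. So
(\ref{eq:ss}) and (\ref{eq:siu}) give $H(a,b;a,b)=0$ for $a\in E$ and $b\in E'$.
By (\ref{eq:null}), $R(E,\ov{E'})=0$. In particular, $\rho$ vanishes on $E\cap E'$.
Over $O$, we therefore have a decomposition $T=E\oplus E'$ which splits $H$. It is
orthogonal and parallel by lemma~\ref{lemma:bianchi}.

At a point of $X'$, the spaces $E$ and $E'$ are orthogonal if and only if the map
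$z\mapsto(f''z,\phi(z,\cdot))$ has rank at most $k$. This holds on $O$, and so it
holds everywhere. Thus $E\oplus E'$ is an orthogonal splitting of $H$ on all of $X'$.
It follows that every operator $R(u,v)$ preserves $E$, and that its restriction to
$E$ depends only on the components of $u$ and $v$ in $E\oplus\ov E$. When
$u,v\in W$, these components lie in $E$, so the restriction is zero. Together with
(\ref{eq:kills}), this gives $R(W,W)=0$ on $X'$, and hence on $X$. So
$\nabla^{0,1}$ makes $f^*T$ and $f^*\ov T$ into holomorphic bundles, and $X-X'$ is a
proper analytic subset.

Let $z$ be a local holomorphic vector field on $X'$, and let $e$ be a holomorphic
section of $E$. Then $\nabla^{0,1}\nabla_ze$ is given by the curvature, so it takes
values in $E$. Hence the second fundamental form of $E$ is a holomorphic section of
$\Omega^1_X\otimes E^*\otimes(f^*T/E)$. It vanishes on $O$, and $X'$ is connected. So
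$E$ is parallel on $X'$. Any loop based in $X'$ can be perturbed to avoid $X-X'$.
Therefore the whole holonomy group of $f^*T$ preserves the fiber of $E$.
\end{proof}

\begin{lemma}\label{lemma:descend}
The only parallel subbundles of $f^*T$ are $0$ and $f^*T$.
\end{lemma}

\begin{proof}
Let $E$ be parallel. Choose a regular value $y$ of $f$. It has an odd number of
preimages $x_i$, and we set $E_i=E_{x_i}\subseteq T_y$. Let $\gamma:[0,1]\to Y$ be a
smooth path from $y$ to $y$ which is transverse to $f$. Then
$\{(t,x)\,|\,\gamma(t)=f(x)\}$ is a finite disjoint union of circles and arcs,
with boundary $\{0,1\}\times f^{-1}(y)$. By parity, one of the arcs joins $t=0$ to
$t=1$. Its image in $Y$ runs through $\gamma$, possibly with backtracking. So the
holonomy $h$ of $\gamma$ satisfies $hE_i=E_j$ for some $i$ and $j$.

Transverse paths are dense. Thus the restricted holonomy group is covered by the
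finitely many closed sets $\{h\,|\,hE_i=E_j\}$. Each of these is empty or a coset of
the stabilizer of $E_i$. As the group is connected, it stabilizes some $E_i$. The
lemma now follows from irreducibility.
\end{proof}

In the next three lemmas, we assume that $f'$ and $f''$ are invertible on $X'$.
Then $R(W,W)=0$ by (\ref{eq:kills}), so $X-X'$ is again a proper analytic subset. Let
$X^o\subseteq X'$ be the open set where $f$ is a local diffeomorphism. By Sard's
theorem, $f(X^o)$ is dense in $Y$.

Near a point of $X^o$, we use $f$ to identify $X$ and $Y$ as smooth manifolds.
Let $\alpha=f''\circ f'^{-1}:T\to\ov T$, and set
$$Ax=\ov{\alpha x},\qquad \hat x=x+\alpha x,\qquad
\sigma(x,y)=g(\alpha x,y)=\langle y,Ax\rangle.$$
Thus $A$ is antilinear, $\bar\alpha\alpha=A^2$, and $W=\{\hat x\,|\,x\in T\}$. The
equation $R(W,W)=0$ reads
\begin{equation}\label{eq:sym}
R(x,\ov{Az})=R(z,\ov{Ax}).
\end{equation}
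We also have
\begin{equation}\label{eq:codazzi}
\nabla_{\bar u}\alpha=0\ \mbox{ for }u\in W,\qquad
(\nabla_{\hat x}\alpha)z=(\nabla_{\hat z}\alpha)x.
\end{equation}
The first equation holds because $f'$ and $f''$ are holomorphic. For the second, the
difference of the two sides lies in $\ov T$, and it is congruent modulo $W$ to
$[\hat x,\hat z]\in W$. But $W\cap\ov T=0$.

\begin{lemma}\label{lemma:algebra}
Suppose that $T$ has a basis, at some point of $X^o$, with $Ae_i=\lambda_ie_i$ and
$\lambda_i>0$. Then the eigenspaces of $A^2$ split $H$. On each eigenspace,
$H_{ijkl}=H(e_i,e_j;e_k,e_l)$ is symmetric in all four indices.
\end{lemma}

\begin{proof}
Equation (\ref{eq:sym}) gives $\lambda_kH_{ijkl}=\lambda_iH_{kjil}$. If we apply this
to $H_{klij}$ and conjugate, we get $\lambda_iH_{ijkl}=\lambda_kH_{kjil}$. So
$H_{ijkl}=0$ when $\lambda_i\not=\lambda_k$, and $H_{ijkl}=H_{kjil}$ otherwise.
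\end{proof}

\begin{lemma}\label{lemma:symmetric}
The form $\sigma$ is symmetric on $X^o$.
\end{lemma}

\begin{proof}
The assertion is equivalent to the symmetry of the holomorphic tensor $\phi$. So it
suffices to prove it on an open subset of $O$. Taking the trace of (\ref{eq:sym})
shows that the nondegenerate bilinear form $\rho(x,Az)$ is symmetric there. By
Takagi's factorization, it is diagonal with positive entries in some
$\rho$-orthonormal basis. This basis satisfies the hypothesis of
lemma~\ref{lemma:algebra}. After shrinking $O$, the eigenspaces of $A^2$ form smooth
bundles. They are orthogonal and parallel by lemma~\ref{lemma:bianchi}. We will be
done once we know that they are lines.

Let $V$ be one of them, with eigenvalue $\lambda^2$. For $u\in W$, we have
$\nabla_u\bar\alpha=0$. Differentiating $\bar\alpha\alpha=\lambda^2$ therefore gives
\begin{equation}\label{eq:scalar}
\nabla_u\alpha=u(\log\lambda^2)\,\alpha\quad\mbox{on }V.
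\end{equation}
Suppose that $\dim V\ge 2$. Then (\ref{eq:codazzi}), applied to independent vectors
$x,z\in V$, yields $\hat x(\lambda)=0$. The vectors $\hat x$ and their conjugates
span $V\oplus\ov V$. So $\sigma|_V$ is a parallel nondegenerate bilinear form on each
leaf of $V$. Its determinant is a parallel trivialization of the square of the
canonical bundle. The leaves are then Ricci flat, contradicting $\rho>0$.
\end{proof}

\begin{lemma}\label{lemma:isdiag}
$H$ is diagonal at every point of $Y$.
\end{lemma}

\begin{proof}
We can now apply Takagi's factorization to $\sigma$ and the metric. At each point of
$X^o$, this gives a unitary basis with $Ae_i=\lambda_ie_i$ and $\lambda_i>0$. We
have $\lambda_i\not=1$, because $W$ contains no nonzero real vector. The eigenspaces
of $A^2$ are orthogonal, and they split $H$. We work on the dense open subset of
$X^o$ where they form smooth bundles. Let $V$ be one of dimension at least two,
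with eigenvalue $\lambda^2$.

The tensor $\psi(z,x,y)=(\nabla_{\hat z}\sigma)(x,y)$ on $T$ is totally symmetric,
by (\ref{eq:codazzi}) and lemma~\ref{lemma:symmetric}. Since $\sigma(V,V^\perp)=0$,
the restriction of $\nabla\sigma$ to $V$ is the derivative of $\sigma|_V$ for the
induced connection on $V$. The proof of (\ref{eq:scalar}) applies to this
connection, and gives
$$\psi(z,x,y)=\beta(z)\sigma(x,y)\quad\mbox{for }x,y\in V,\ z\in T,$$
where $\beta(z)=\hat z(\log\lambda^2)$. By symmetry, and since $\dim V\ge2$, we
get $\beta|_V=0$. So $\psi(x,x,x)=0$ for every section $x$ of $V$. Let $w\in V$ and
$u=\hat w$. Differentiation yields
\begin{equation}\label{eq:first}
(\nabla_{\bar u}\psi)(x,x,x)=-3\beta(\nabla_{\bar u}x)\,\sigma(x,x).
\end{equation}
The left side can also be computed from the curvature. Extend $u$ and $\hat z$ to
holomorphic vector fields on $X$. Then $[\bar u,\hat z]$, $\nabla_{\bar u}z$ and
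$\nabla_{\bar u}\sigma$ all vanish, so
$(\nabla_{\bar u}\psi)(z,\cdot,\cdot)=R(\bar u,\hat z)\sigma$. By (\ref{eq:sym}),
$$R(\hat z,\bar u)=R(z,\bar w)-R(Aw,\ov{Az})=(1-\lambda^2)R(z,\bar w).$$
Therefore
\begin{equation}\label{eq:second}
(\nabla_{\bar u}\psi)(x,x,x)=-2(1-\lambda^2)H(x,x;w,Ax).
\end{equation}

Use the basis $e_i$ of $V$ to define the polynomials
$h=\sum H_{ijkl}x_ix_jx_kx_l$ and $q=\sum x_i^2$. By lemma~\ref{lemma:algebra},
$H(x,x;e_k,Ax)=\frac{\lambda}{4}\,\partial h/\partial x_k$, while
$\sigma(x,x)=\lambda q$. Comparing (\ref{eq:first}) with (\ref{eq:second}), we see that
all partial derivatives of the quartic $h$ vanish on the reduced quadric $q=0$. So
$h=3\kappa q^2$ for a scalar $\kappa$, and $\kappa\ge0$ because $H_{1111}\ge0$. In
other words, either $H$ vanishes on $V$, or $V$ is a block.

This proves that $H$ is elementary on a dense subset of $Y$, and hence everywhere. If
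$\kappa$ were positive at some point, then $V$ would be parallel near that point by
lemma~\ref{lemma:parallel}. The right side of (\ref{eq:first}) would vanish, since
$\beta|_V=0$, and (\ref{eq:second}) would give $h=0$. So $H$ vanishes on each
eigenspace of dimension at least two. Thus $H$ is diagonal on a dense subset of $Y$,
and hence everywhere.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
If $f'$ and $f''$ were both invertible on $X'$, then lemma~\ref{lemma:isdiag} and
theorem~\ref{thm:diag} would show that the universal cover of $Y$ is a product of
$n\ge2$ factors. So one of them has a kernel. Replacing $X$ by its conjugate
interchanges their ranks, so we can assume that this is $f''$. The bundle $E$ of
lemma~\ref{lemma:kernel} is then nonzero, and it equals $f^*T$ by
lemma~\ref{lemma:descend}. Hence $f''=0$, and $f$ is holomorphic.

We finish as in \cite{siu1}. A positive dimensional component of a fiber would have a
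nonzero homology class, since $X$ is K\"ahler, and this class would be killed by
$f_*$. So $f$ is finite. As it has degree one, it is biholomorphic.
\end{proof}

\section{Very general hypersurfaces}

Rigidity leaves few parameters in a seminegatively curved manifold, and this
restricts the varieties onto which it can map. Below, a very general point of a
parameter space is one which avoids countably many locally closed analytic subsets
of positive codimension.

\begin{thm}\label{thm:dom}
Let $X\subset\PP^{n+1}$ be a very general hypersurface of dimension $n\ge2$ and degree
at least $n+3$. There is no dominant meromorphic map to $X$ from a compact K\"ahler
manifold, of any dimension, with strongly seminegative curvature.
\end{thm}

By lemma~\ref{lemma:surf}, this includes the statement about quintic surfaces in the
introduction.

\begin{lemma}\label{lemma:count}
There is a countable set $\cB$ of projective manifolds with the following property.
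Every compact K\"ahler manifold with strongly seminegative curvature has a finite cover
which is a holomorphic torus bundle over $C_1\times\cdots\times C_k\times B$, where
the $C_i$ are curves and $B\in\cB$.
\end{lemma}

\begin{proof}
The base $N$ in theorem~\ref{thm:liu}(1) is projective and strongly seminegative, and
its universal cover has no Euclidean factor. After passing to a finite cover, write it
as a Riemannian product of as many compact factors as possible. These factors are
K\"ahler. Eberlein \cite[\S4]{eberlein} has shown that a compact nonpositively curved
manifold is locally symmetric, provided that its universal cover is reducible and has no
Euclidean factor, and that none of its finite covers is a product. So each factor of
dimension at least two is either locally irreducible, or the quotient of a Hermitian
symmetric space by an irreducible lattice. Its fundamental group determines it as a
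complex manifold up to finitely many choices. This follows from theorem~\ref{thm:main}
in the first case, and from Mostow's rigidity theorem \cite{mostow} in the second.
There are only countably many finitely presented groups. We let $\cB$ consist of all
finite products of such factors.
\end{proof}

The rest of the proof uses Mumford--Tate groups in the manner of Deligne
\cite[\S7]{deligne} and Schoen \cite{schoen}.

\begin{proof}[Proof of theorem \ref{thm:dom}]
Let $V$ be the primitive part of $H^n(X,\Q)$. The Zariski closure of the monodromy
group of the family of smooth hypersurfaces contains $Sp(V)$ or $SO(V)$, according to the
parity of $n$ \cite{beauville}. For very general $X$, so does the Mumford--Tate group
of $V$ \cite[7.5]{deligne}. In particular, $V$ is an irreducible Hodge structure. The
Lie algebra $\fs$ of $Sp(V)$ or $SO(V)$ is simple, and it is a Hodge substructure of
$\End(V)$. It has a nonzero part of type $(n,-n)$, because $h^{n,0}(X)\ge2$.

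As $X$ moves, $\fs$ forms a polarized variation of Hodge structure with infinite
monodromy, so its Hodge filtration is not locally constant. The locus where $\fs$ is
isomorphic to a given rational Hodge structure is therefore a countable union of
analytic sets of positive codimension. For very general $X$, we can thus assume that
$\fs$ is not isomorphic to a Hodge substructure of $\End(H^*(B,\Q))$ for any $B\in\cB$.

Suppose that $Y$ dominates $X$. We can take $Y$ to be a torus bundle over
$N=C_1\times\cdots\times C_k\times B$, as in lemma~\ref{lemma:count}. The sections of
$K_X$ pull back to sections of $\Omega^n_Y$, and this bundle is trivial along each
torus. So their ratios are constant on the tori. As $K_X$ is very ample, the map
factors through a dominant rational map from $N$ to $X$. Its graph induces a morphism of
Hodge structures $V\to H^n(N,\Q)$. This is nonzero on $n$-forms, hence injective.

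Let $H_1=\bigoplus H^1(C_i,\Q)$ and $H_2=H^*(B,\Q)$, and let $G$ be the Mumford--Tate
group of $H_1\oplus H_2$. By the K\"unneth formula, $G$ maps onto the Mumford--Tate
group of $V$. Since $G$ is reductive, $\fs$ can be identified, as a Hodge structure,
with a simple ideal of its Lie algebra. This ideal acts faithfully on $H_1$ or on
$H_2$. So $\fs$ is a Hodge substructure of $\End(H_1)$ or of $\End(H_2)$. The first
has no part of type $(n,-n)$, and the second was excluded by the choice of $X$.
\end{proof}

\end{document}
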